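\documentclass[12pt, letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\wh}{\widehat}

\theoremstyle{plain}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Hyperbolic Coxeter groups of every dimension\\ that virtually fiber with kernel of type $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ we construct infinitely many quasi-isometry classes of hyperbolic right-angled Coxeter groups of virtual cohomological dimension $n$ that virtually fiber over $\Z$ with kernel of type $F$. We do the same with kernel of type $F_k$ but not $F_{k+1}$ for all $1\leq k<n$, which is the whole possible range. Every hyperbolic right-angled Coxeter group is a special subgroup of one of our examples. The construction gives a Morse function whose ascending and descending links all have one prescribed homotopy type.
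\end{abstract}

\section{Introduction}

A group \emph{virtually fibers} if one of its finite index subgroups maps onto $\Z$ with finitely generated kernel. The finiteness properties of the kernel measure how closely this map resembles a bundle over the circle with compact fiber. Recall that a group is of type $F_k$ if it has a classifying space with finite $k$-skeleton, and of type $F$ if it has a finite classifying space. We write $FP_k$ for the homological analogue of $F_k$ over $\Z$. For right-angled Coxeter groups, the main tool for studying these properties is Bestvina--Brady Morse theory \cite{BB}, applied to the height functions of Jankiewicz, Norin, and Wise \cite{JNW}.

Lafont, Minemyer, Sorcar, Stover, and Wells \cite{LMSSW}, building on work of Osajda \cite{Osajda}, found infinitely many hyperbolic right-angled Coxeter groups that virtually fiber in each virtual cohomological dimension (vcd) $n\geq 2$. For $n\geq 3$, Italiano, Migliorini, and Ng \cite{IMN} made the kernel finitely presented, obtained infinitely many quasi-isometry classes, and gave examples where the kernel is of type $F_2$ but not $F_n$. As far as we know, this is the strongest earlier result for hyperbolic Coxeter groups of arbitrary dimension. Among other hyperbolic groups, kernels of type $F_k$ but not $F_{k+1}$ were found by Brady for $k=2$ \cite{Brady}, and by Llosa Isenrich and Py for all $k$, in complex hyperbolic lattices of dimension $2k+2$ \cite{LIP}. The first non-hyperbolic kernel of type $F$ is due to Italiano, Martelli, and Migliorini \cite{IMM}.

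We show that hyperbolic right-angled Coxeter groups realize all of these finiteness properties, in every dimension where they can occur.

\begin{mainthm}
Let $n\geq 2$. Infinitely many quasi-isometry classes contain a hyperbolic right-angled Coxeter group of vcd $n$ that virtually fibers with kernel of type $F$. For each $1\leq k\leq n-1$, the same holds with kernel of type $F_k$ but not $F_{k+1}$.
\end{mainthm}

The range of $k$ cannot be enlarged, because a group of cohomological dimension at most $n$ and type $F_n$ is of type $F_k$ for all $k$. The Main Theorem follows by taking $X$ to be a point or a $k$-sphere in the next result, which parallels the theorem of Bestvina and Brady on right-angled Artin groups. A simplicial complex is \emph{$5$-large} if it is flag and has no \emph{square}, meaning an embedded $4$-cycle without a diagonal. The finite $5$-large complexes are exactly the nerves of the hyperbolic right-angled Coxeter groups \cite[Ch.\ 12]{Davis}.

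\begin{thm}\label{thm:general}
Let $n\geq 2$, let $X$ be a finite connected simplicial complex with $\dim X\leq n-1$, and let $A$ be a finite $5$-large complex with $\dim A\leq n-2$. There are infinitely many pairwise non-quasi-isometric hyperbolic right-angled Coxeter groups $G$ of vcd $n$ with the following properties. The nerve of $G$ contains $A$ as a full subcomplex, and a torsion-free finite index subgroup of $G$ maps onto $\Z$ with a kernel that is
\begin{enumerate}
\item of type $F$ if and only if $X$ is contractible;
\item of type $F_k$ if and only if $X$ is $(k-1)$-connected;
\item of type $FP_k$ if and only if $\widetilde H_i(X;\Z)=0$ for all $i<k$.
\end{enumerate}
\end{thm}

In particular, every hyperbolic right-angled Coxeter group is a special subgroup of one that virtually fibers with kernel of type $F$.

The proof uses $5$-large complexes whose vertices are switched on and off by a system of moves. The subcomplexes spanned by the vertices that are on will be called \emph{states}. Up to homotopy, they are the ascending and descending links of a Morse function. There are three steps.

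\begin{enumerate}
\item We define an \emph{$m$-cell} to be a substitute for the $m$-simplex that has convex boundary and contractible states. Replacing the simplices of $X$ by cells gives a $5$-large complex whose states are all homotopy equivalent to $X$. This reduces Theorem~\ref{thm:general} to the existence of cells (Sections~\ref{sec:labels} and~\ref{sec:main}).

\item We build a $2$-cell from a $2$-complex in which the vertices that are off never make more than one puncture. The puncture is repaired by disks that can be switched in and out. The switches need repairs of their own, and the construction closes up because one disk can serve many switches (Section~\ref{sec:two}).

\item For $m\geq 3$ we use a theorem of Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} to build an $(m-1)$-complex $Q$ that has far more places to attach a cylinder than it has $(m-1)$-simplices. These cylinders stand in for the $m$-cells that would be needed to cone off $Q$. Their effect on homology differs from that of true cells by a map whose square is zero. A cylinder left unused supplies the boundary of the new $m$-cell (Section~\ref{sec:high}).
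\end{enumerate}

\begin{rmk}
Several ingredients are borrowed. Thickening vertices into simplices, and forcing the missing vertices to be pairwise adjacent, are ideas from \cite{LMSSW}. The triangulated disk in Section~\ref{sec:puncture} is the collared cone of \cite{IMN}. Our notion of convexity is the $3$-convexity of \cite{JS}. Replacing simplices one dimension at a time is familiar from hyperbolization and from the Kan--Thurston theorem \cite{KT}, and the graph in Lemma~\ref{lem:one} is similar to the graphs used by Lodha \cite{Lodha}.
\end{rmk}

\section{Labels, Collars, and Cells}\label{sec:labels}

Apart from Davis complexes, all complexes are finite. See \cite{Davis} for background on Coxeter groups.

\subsection{Labels and Morse theory}

We need a slight extension of the systems of moves of \cite{JNW}. Put $\Omega=\Z_2^{\mathbb N}$ and call its elements \emph{settings}. Let $\overline\omega$ be the result of changing every coordinate of $\omega$.

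\begin{defn}
A \emph{label} of rank $k\geq1$ is a function $\ell\colon\Omega\to\Z_2^k$ together with an action of $\Z_2^k$ on $\Omega$ such that
\[ \ell(g\omega)=g+\ell(\omega),\qquad \ell(\overline\omega)=(1,\dots,1)+\ell(\omega). \]
It must be \emph{supported} on a finite set $I$ of coordinates. This means that $\ell$ factors through $\Z_2^I$, and that the action is the product of an action on $\Z_2^I$ with the trivial action on the other coordinates. Two labels are \emph{compatible} if their actions commute and each action preserves the other function.

A \emph{labeled complex} is a $5$-large complex $L$ with a label $\ell_v$ at each vertex $v$, such that adjacent vertices have compatible labels. The vertex $v$ is \emph{off} at $\omega$ if $\ell_v(\omega)=0$, and \emph{on} otherwise. The \emph{state} $L_\omega$ is the full subcomplex spanned by the vertices that are on.
\end{defn}

Labels with disjoint supports are compatible. We can always rename the coordinates used by a labeled complex so that they are \emph{fresh}, that is, not used elsewhere.

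\begin{lem}\label{lem:label}
Suppose that $E\subset\Z_2^I$ is disjoint from $\overline E$ and that $|E|$ is a power of two. Then some label supported on $I$ is off exactly on $E$.
\end{lem}

\begin{proof}
For a suitable $k$, choose a bijection $\Z_2^I\to\Z_2^k\times E$ that takes $E$ to $\{0\}\times E$ and conjugates $\omega\mapsto\overline\omega$ to addition of $(1,\dots,1)$. This is possible because both involutions are free. Let $\ell$ be the first component, and let $\Z_2^k$ act on the first factor.
\end{proof}

Let $\Th(L)$ be the flag complex obtained from $L$ by replacing each vertex $v$ of rank $k$ with vertices $(v,1),\dots,(v,k)$. Two distinct vertices are adjacent if their images in $L$ are equal or adjacent. This complex is $5$-large, so the right-angled Coxeter group $G_L$ with nerve $\Th(L)$ is hyperbolic. Each full subcomplex of $\Th(L)$ projects by a homotopy equivalence onto a full subcomplex of $L$.

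By \cite[Cor.\ 8.5.5]{Davis}, $\vcd G_L$ is the largest $j$ such that $\widetilde H^{j-1}(\Th(L)\setminus\sigma)\neq0$ for some possibly empty simplex $\sigma$. Applying this formula to $G_L$ and to its special subgroups gives the following.

\begin{lem}\label{lem:vcd}
If $\dim L\leq n-1$ and some full subcomplex of $L$ has $\widetilde H^{n-1}\neq0$, then $\vcd G_L=n$.
\end{lem}

\begin{prop}\label{prop:morse}
Let $L$ be a labeled complex and $X$ a connected complex. Suppose that a map $L\to X$ restricts to a homotopy equivalence on every state. Then a torsion-free finite index subgroup of $G_L$ maps onto $\Z$ with kernel satisfying (1)--(3) of Theorem~\ref{thm:general}.
\end{prop}

\begin{proof}
Let the generator $(v,i)$ act on $\Omega$ as the $i$th basis vector does in the label of $v$. By compatibility this defines an action of $G_L$, and its orbits are finite. Fix a setting $\omega_0$. In the Davis complex $\Sigma$, direct the edge of type $(v,i)$ at the vertex $w$ away from $w$ if and only if the $i$th coordinate of $\ell_v(w^{-1}\omega_0)$ is $1$. The two ends of an edge agree on its direction, and opposite sides of a $2$-cube have the same direction. Hence there is a Morse function $\varphi\colon\Sigma\to\mathbb R$, affine on cubes and integral on vertices, that increases by one along each directed edge. With $\omega=w^{-1}\omega_0$, the ascending and descending links at $w$ project by homotopy equivalences onto $L_\omega$ and $L_{\overline\omega}$.

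Choose a torsion-free finite index subgroup fixing $\omega_0$. Its elements change $\varphi$ by constants. This gives a homomorphism to $\Z$, which is nonzero because $\varphi$ is unbounded. Its kernel $N$ acts freely and cocompactly on each $\Sigma_t=\varphi^{-1}[-t,t]$. By the Morse lemma \cite[\S2]{BB}, enlarging an interval changes its preimage, up to homotopy, by coning off ascending and descending links. Since $\Sigma$ is contractible, $\Sigma_0$ is contractible, $(k-1)$-connected, or $(k-1)$-acyclic whenever $X$ is. This proves the three ``if'' statements.

For the converses, suppose that $j$ is minimal with $\widetilde H_j(X)\neq0$. Given $t\geq0$, choose a vertex $w$ with $\varphi(w)>t+1$, and put $U=\varphi^{-1}[0,\varphi(w)-\frac12]$. Geodesic projection to the link of $w$ gives a map $\Sigma\setminus\{w\}\to\Th(L)\to X$. It is surjective on $H_j(U)$, since $U$ contains a copy of the descending link of $w$. The map $H_j(\Sigma_0)\to H_j(U)$ is surjective by the Morse lemma. So $H_j(\Sigma_0)\to H_j(X)$ is nonzero, and it factors through $H_j(\Sigma_t)$. If $N$ were of type $FP_{j+1}$, Brown's criterion \cite[Thm.\ 2.2]{Brown} would make $H_j(\Sigma_0)\to H_j(\Sigma_t)$ zero for large $t$. Thus $N$ is not of type $FP_{j+1}$. The same argument with $\pi_1$ in place of $H_j$, using \cite[Thm.\ 3.2]{Brown}, shows that $N$ is not finitely presented if $\pi_1(X)\neq1$. The Hurewicz and Whitehead theorems finish the proof.
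\end{proof}

\subsection{Convex subcomplexes and collars}

A full subcomplex $C$ of a flag complex $B$ is \emph{convex} if, for every vertex of $B$ outside $C$, its neighbors in $C$ span a possibly empty simplex. A convex subcomplex of a convex subcomplex is convex.

\begin{lem}\label{lem:glue}
Let $B_1$ and $B_2$ be $5$-large, and let $C$ be full in $B_1$ and convex in $B_2$. Then $B_1\cup_CB_2$ is $5$-large, and $B_1$ is convex in it.
\end{lem}

\begin{proof}
Every clique lies in $B_1$ or in $B_2$. A square lying in neither has opposite vertices in $B_1\setminus C$ and $B_2\setminus C$. Its other two vertices lie in $C$, so they are adjacent by convexity, a contradiction. The last statement is immediate.
\end{proof}

Let $A$ and $B$ be simplicial complexes, with a subcomplex $B_a\subset B$ for each vertex $a$ of $A$. Assume that $\sigma(y)=\{a: y\in B_a\}$ is a possibly empty simplex of $A$ for each $y\in B$. For a nonempty simplex $\sigma$ of $A$, put $B_\sigma=\bigcap_{a\in\sigma}B_a$. The \emph{collar} is the subcomplex
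\[ \C(A,B)=A\cup B\cup\bigcup_{\sigma}\sigma*B_\sigma \]
of the join $A*B$. For subcomplexes $A'\subset A$ and $B'\subset B$, we form $\C(A',B')$ using the sets $B_a\cap B'$, unless stated otherwise.

\begin{lem}\label{lem:collar}
Collars have the following properties.
\begin{enumerate}
\item If every $B_\sigma$ is contractible, then $B\hookrightarrow\C(A,B)$ is a homotopy equivalence.
\item If the $B_a$ cover $B$, then $A\hookrightarrow\C(A,B)$ is a homotopy equivalence.
\item A homotopy equivalence $B\to B'$ that restricts to homotopy equivalences $B_\sigma\to B'_\sigma$ induces a homotopy equivalence $\C(A,B)\to\C(A,B')$.
\item Suppose that $A$ and $B$ are $5$-large, that each $B_a$ is convex, and that $\sigma(y)$ and $\sigma(y')$ are nested whenever $y$ and $y'$ are adjacent vertices. Then $\C(A,B)$ is $5$-large, and $A$ is convex in it.
\end{enumerate}
\end{lem}

\begin{proof}
The collar is the double mapping cylinder of the projections from $\bigcup\sigma\times B_\sigma$ to $A$ and to $B$. Their fibers are the sets $B_\sigma$ and the simplices $\sigma(y)$, respectively. A piecewise linear map of compact polyhedra with contractible fibers is a homotopy equivalence, which gives (1) and (2). Part (3) follows from the gluing lemma for homotopy equivalences.

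In (4), flagness and the convexity of $A$ are clear. Consider a square meeting both $A$ and $B$. None of its vertices in $B$ has both neighbors in $A$. So its vertices in $A$ are either two adjacent vertices or a single vertex $a$. In the first case nestedness gives a diagonal, and in the second the convexity of $B_a$ does.
\end{proof}

We will often use the Davis chamber $\Ch(A)$. It is the union of the coordinate cubes $[0,1]^\sigma\subset[0,1]^{V(A)}$ over the simplices $\sigma$ of $A$, including the empty one. Its \emph{mirrors} are the subcomplexes $\Ch(A)_a=\{x_a=1\}$, and their union is $\partial\Ch(A)$. The chamber and all the $\Ch(A)_\sigma$ are contractible, and $\C(A,\Ch(A))$ has dimension $\dim A+1$.

\subsection{Cells and models}

An \emph{ordered} complex is a simplicial complex with a linear order on the vertices of each simplex, compatible with passing to faces. We define cells and models together, by induction on $m$.

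\begin{defn}
Suppose that cells $D_j$ have been chosen for $j<m$. The \emph{model} $\wh X$ of an ordered complex $X$ of dimension less than $m$ is built by attaching, for each $j$-simplex $\sigma$ in order of increasing dimension, a copy of $D_j$ along $\wh{\partial\sigma}\cong\wh{\partial\Delta^j}$. The vertices added at this step have \emph{carrier} $\sigma$.

An \emph{$m$-cell} is a labeled complex $D_m$ of dimension at most $m$ that contains $\wh{\partial\Delta^m}$ as a convex subcomplex, with the same labels, and all of whose states are contractible.
\end{defn}

Note that $\wh{Y}\cap\wh{Y'}=\wh{Y\cap Y'}$ for subcomplexes $Y,Y'\subset X$.

\begin{lem}\label{lem:model}
Suppose that cells have been chosen up to the dimension of the ordered complex $X$.
\begin{enumerate}
\item The model $\wh X$ is a labeled complex. Adjacent vertices have nested carriers, and $\wh Y$ is convex in $\wh X$ for every subcomplex $Y$.
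\item There is a map $\wh X\to X$ that takes each $\wh Y$ into $Y$ and restricts to a homotopy equivalence $\wh Y_\omega\to Y$ for all $Y$ and $\omega$.
\item Let $\C(A,X)$ be a collar, where $A$ is labeled using coordinates not used by the cells. Then $\C(A,\wh X)$, formed using the $\wh{X_a}$, is a labeled complex in which $A$ is convex. Its dimension is at most that of $\C(A,X)$, and the map in (2) induces homotopy equivalences $\C(A,\wh X)_\omega\to\C(A_\omega,X)$.
\end{enumerate}
\end{lem}

\begin{proof}
Build $X$ from $Y$ one simplex at a time. By induction on the number of simplices, Lemma~\ref{lem:glue} shows that $\wh X$ is $5$-large and $\wh Y$ is convex. An edge added with a cell lies in that cell and has a new vertex as an endpoint. This gives the rest of (1). For (2), extend the map over the cell of $\sigma$ using the contractibility of $\sigma$, and apply the gluing lemma. Part (3) follows from (1), (2), and Lemma~\ref{lem:collar}.
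\end{proof}

Let $D_0$ consist of two nonadjacent vertices, with the two rank one labels supported on the first coordinate. Exactly one of them is on at each setting. The next lemma provides $D_1$, together with a graph that we will need in Section~\ref{sec:two}.

\begin{lem}\label{lem:one}
There is a $1$-cell. There is also a labeled graph $S$ with four pairwise disjoint \emph{special} edges, such that every state of $S$ is a cycle containing exactly one special edge.
\end{lem}

\begin{proof}
Let $q$ be a large prime, and let $U^0,U^1,V^0,V^1$ be copies of $\Z/q$. Divide $2^0,\dots,2^7$ into four pairs, indexed by $(\epsilon,\delta)\in\Z_2^2$. Join $i\in U^\epsilon$ to $j\in V^\delta$ when $j-i$ belongs to the pair indexed by $(\epsilon,\delta)$, and call the resulting bipartite graph $S$. A sum of two powers of two determines its summands, and distinct edges at a vertex have distinct differences. Hence $S$ has no $4$-cycles.

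Give $S$ rank one labels, so that $U^\epsilon$ is on when the first coordinate is $\epsilon$ and $V^\delta$ is on when the second is $\delta$. The four states are edge-disjoint cycles of length $2q$. Choose pairwise disjoint special edges, one from each, and delete them to obtain $D_1$. Its states are paths. Since degrees are at most four and $q$ is large, we can choose two vertices in $U^0$ and two in $U^1$ at pairwise distance at least three. They form a convex copy of $\wh{\partial\Delta^1}$.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

The following proposition is proved in Section~\ref{sec:two} for $m=2$ and in Section~\ref{sec:high} for $m\geq3$.

\begin{prop}\label{prop:cells}
The cells $D_0,D_1$ extend to a sequence of cells $D_m$ for all $m\geq0$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $t\geq1$, and choose an ordered triangulation of
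\[ M=X\vee\Ch(A)\vee\bigl(S^{n-2}\times[0,1]\bigr)\vee e_1\vee\dots\vee e_t, \]
where each $e_i$ is an edge. The wedge point $o$ is the origin of $\Ch(A)$, lies in $S^{n-2}\times\{\frac12\}$, and is an endpoint of each $e_i$. Let $A^+$ be the union of $A$ and two isolated vertices $b_0,b_1$. For $a\in A$ let $M_a$ be the mirror of $a$, and put $M_{b_i}=S^{n-2}\times\{i\}$. Give the vertices of $A$ rank one labels on distinct fresh coordinates. Use one more fresh coordinate to make exactly one of $b_0,b_1$ on at each setting.

By Lemma~\ref{lem:model}, $L=\C(A^+,\wh M)$ is a labeled complex of dimension at most $n-1$, and $A$ is a full subcomplex of $\Th(L)$. By Lemma~\ref{lem:collar}(1), $\C(A^+_\omega,M)$ is a wedge of $X$ with contractible complexes. Collapsing everything outside $X$ to $o$ therefore gives a map $L\to\C(A^+,M)\to X$ that is a homotopy equivalence on every state, and Proposition~\ref{prop:morse} applies. The full subcomplex spanned by $\wh M_\omega$, $b_0$, and $b_1$ is homotopy equivalent to $X\vee S^{n-1}$, so $\vcd G_L=n$ by Lemma~\ref{lem:vcd}.

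It remains to distinguish infinitely many quasi-isometry classes as $t$ varies. The kernel is infinite and finitely generated, so $G=G_L$ is one-ended. Let $c(G)$ be the supremum of the number of components of $\partial G\setminus\{x,y\}$ over all pairs $x\neq y$. This is a quasi-isometry invariant, and it suffices to show that $t\leq c(G)<\infty$.

The finiteness is well known (compare \cite{Bowditch}), and we recall the reason. The boundary is connected and locally connected and has no cut point \cite{BM,Swarup}. So each component of $\partial G\setminus\{x,y\}$ accumulates at both $x$ and $y$. Since $G$ acts cocompactly on pairs of distinct boundary points, we may assume that $d(x,y)\geq2\epsilon$ for a fixed $\epsilon>0$. Each component then contains a point at distance at least $\epsilon$ from both $x$ and $y$. By uniform local connectedness these points are uniformly separated, so their number is bounded.

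For the lower bound, $G$ is an amalgam of $G_{\wh{e_1}},\dots,G_{\wh{e_t}}$ and one more special subgroup over the infinite dihedral group $G_{\wh o}$. The Davis complex of $G_{\wh o}$ is thus a line that separates the Davis complexes of the $G_{\wh{e_i}}$ from one another. A geodesic ray not asymptotic to this line eventually stays in one complementary component, which depends on the endpoint of the ray in a locally constant way. Each $G_{\wh{e_i}}$ is non-elementary, so removing the ends of the line from $\partial G$ leaves at least $t$ components.
\end{proof}

\section{Constructing the two-dimensional cell}\label{sec:two}

We will fill $\wh{\partial\Delta^2}$ using a large $2$-complex $K$. The main device is the cone $p*S$ on the graph of Lemma~\ref{lem:one}. Its state is a disk or a circle according to whether $p$ is on or off, and the label of $p$ may depend on any coordinates that $S$ does not use. We call $p$ a \emph{switch}.

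\subsection{Labels that make at most one puncture}\label{sec:puncture}

Given a $2$-dimensional simplicial complex $K$, define a subdivision $K^\sharp$ as follows. Divide each edge into three. Inside a triangle with boundary cycle $b_1,\dots,b_9$, add a cycle $c_1,\dots,c_9$, join $c_i$ to $b_i$ and $b_{i+1}$, and cone off the new cycle with a central vertex. The subdivided edge and triangle are $5$-large and have convex boundary. As in Lemma~\ref{lem:model}, it follows that $K^\sharp$ is $5$-large, that adjacent vertices have nested carriers, and that $Y^\sharp$ is convex for every subcomplex $Y\subset K$.

\begin{lem}\label{lem:log}
Suppose that $K$ has $N$ vertices, each of degree at most $d$. Then $K^\sharp$ can be labeled, using $O_d(\log N)$ coordinates, so that at every setting the vertices that are off span a possibly empty simplex.
\end{lem}

\begin{proof}
Color the vertices of $K^\sharp$ with $O_d(1)$ colors so that distinct vertices at distance at most two have different colors. For each unordered pair of possibly equal colors, the vertices with these colors span a disjoint union of vertices and edges. Give its components distinct binary names of a common length $O_d(\log N)$.

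Introduce a coordinate for each ordered pair of colors $(i,j)$ and each position $b$ in the corresponding names. A vertex of color $i$ whose name has a $0$ in position $b$ \emph{demands} that this coordinate be $0$. A vertex of color $j$ whose name has a $1$ there demands that it be $1$. Using Lemma~\ref{lem:label}, label each vertex, on the coordinates where it makes demands, so that it is off exactly when all its demands are met.

Adjacent vertices have the same name for their pair of colors, so they make demands on disjoint sets of coordinates. Distinct nonadjacent vertices have different names, so they make opposite demands on some coordinate and are never both off. (Every vertex has a non-neighbor, and so makes at least one demand.)
\end{proof}

Fix a setting $\omega$, and let $\rho$ be the simplex of vertices that are off. If $\rho$ is nonempty, the \emph{puncture} $z$ is the barycenter of the smallest carrier of a vertex of $\rho$. Otherwise let $z$ be a point outside $K$. Write $K^z$ for the largest subcomplex of $K$ missing $z$.

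\begin{lem}\label{lem:puncture}
For each subcomplex $Y\subset K$, the inclusions of $Y\cap K^z$ into $(Y^\sharp)_\omega$ and into $Y\setminus\{z\}$ are homotopy equivalences.
\end{lem}

\begin{proof}
The second statement follows by radial projection from $z$. For the first, $Y\setminus\rho$ deformation retracts to $(Y^\sharp)_\omega$. A simplex $\eta$ of $K$ meets $\rho$ exactly when it contains $z$, and in that case $\eta\setminus\rho$ deformation retracts to $\partial\eta\setminus\rho$. This is clear for an edge. For a triangle, $\eta\setminus\rho$ is an annulus if $\rho$ misses $\partial\eta$. Otherwise $\rho$ meets $\partial\eta$ in a single face, and both spaces are contractible. Hence $Y\setminus\rho$ also deformation retracts to $Y\cap K^z$.
\end{proof}

\subsection{A collar that tolerates a puncture}

Put $\Lambda=\wh{\partial\Delta^2}\sqcup S$, and let $I$ be a finite set of coordinates supporting its labels. We index its states by $\xi\in\Z_2^I$. Define a graph $\Gamma$, with multiple edges allowed, as follows. It has vertices $a^1,a^2,a^3$ for each vertex $a$ of $\Lambda$, and vertices $e^1,e^2$ for each edge $e$ of $\Lambda$. For each $a$, it contains a complete graph $Y_a$ on the vertices $a^i$ and the vertices $e^i$ with $a\in e$. The $Y_a$ have no edges in common, and $\Gamma$ is their union. They define a collar $\C(\Lambda,\Gamma)$. For a point $z$, let $\Gamma^z$ be the largest subgraph of $\Gamma$ missing $z$.

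\begin{lem}\label{lem:robust}
There are subgraphs $\Gamma_\xi\subset\Gamma$ and $\Gamma_{\xi,z}\subset\Gamma^z$ such that:
\begin{enumerate}
\item $\Gamma_{\xi,z}$ contains $\Gamma_\xi\cap\Gamma^z$ and all vertices of $\Gamma^z$, and equals $\Gamma_\xi$ if $z\notin\Gamma$;
\item the inclusion $\Gamma_{\xi,z}\hookrightarrow\C(\Lambda_\xi,\Gamma^z)$ is a homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Choose a preferred endpoint of each edge of $\Lambda_\xi$. For a vertex $a$ of $\Lambda_\xi$, let $V_a$ be the vertex set of $Y_a$, with $e^2$ removed for each edge $e$ of $\Lambda_\xi$ that prefers $a$. Choose a tree $T_a\subset Y_a$ with vertex set $V_a$. Let $\Gamma_\xi$ be the union of these trees and the graphs $Y_a$ for which $a$ is off.

Now let $z$ be given. Remove $z$ from every $V_a$ containing it. If $z=e^1$ for an edge $e$ of $\Lambda_\xi$, put $e^2$ back into the set from which it was removed. The subgraph of $Y_a\cap\Gamma^z$ spanned by the new set $V_a$ is connected, so the forest $T_a\cap\Gamma^z$ extends to a spanning tree $T'_a$ of it. Let $\Gamma_{\xi,z}$ be the union of $T'=\bigcup T'_a$ and the graphs $Y_a\cap\Gamma^z$ for which $a$ is off. Then (1) holds.

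Let $O$ be the union of the graphs $Y_a\cap\Gamma^z$ for which $a$ is on. Form $\C(\Lambda_\xi,T')$ using the trees $T'_a$, and consider
\[ T'\subset\C(\Lambda_\xi,T')\subset\C(\Lambda_\xi,O). \]
For each edge $ab$ of $\Lambda_\xi$, the intersection $T'_a\cap T'_b$ is one point. So the first inclusion is a homotopy equivalence by Lemma~\ref{lem:collar}(1). The second is one by Lemma~\ref{lem:collar}(2). The rest of $\Gamma^z$ is attached along vertices of $T'$, which gives (2).
\end{proof}

Define an integral cellular $1$-cochain $h$ on $\C(\Lambda,\Gamma)$ as follows. For each special edge $e$ of $S$, write $e=ab$ in a fixed order. Put $h=1$ on the edges from $a$ to $b$, $e^1$, and $e^2$, and on the edges of $Y_a$ that enter $\{e^1,e^2\}$ from outside. Put $h=0$ on all other edges. Since the special edges are disjoint, $h$ vanishes on the boundary of every triangle. Thus $h$ is a cocycle with values in $\{0,\pm1\}$, and it takes the value $\pm1$ on each cycle $S_\xi$.

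\subsection{Units and backups}

Start with the square $[0,1]^2$, which we call a \emph{tile}, and attach $\Gamma$ by identifying its vertices with distinct interior points. Attach further intervals, all of whose endpoints are distinct new interior points: two called $u$ and $u'$, and one called $f_{g,\xi}$ for each $\xi\in\Z_2^I$ and each edge $g$ of $\Gamma$ not in $\Gamma_\xi$. These intervals and the edges of $\Gamma$ are the \emph{arcs}. Orient them, and set $h(u)=h(u')=1$ and $h(f_{g,\xi})=0$.

A word in pairwise disjoint arcs can be \emph{spelled} by a simple piecewise linear curve, which runs over the arcs in order and travels between them in the interior of the tile. Attach disks along simple closed curves spelling the words
\[ u'u^{-1}\qquad\text{and}\qquad w_g=g\,u^{-h(g)}\prod_{\xi\,:\,g\not\subset\Gamma_\xi}f_{g,\xi}\quad(g\text{ an edge of }\Gamma). \]
The resulting space is a \emph{unit}. For each arc $f=f_{g,\xi}$, also choose a simple closed curve $c_f$ spelling $f$, with the $c_f$ disjoint from one another and from $\Gamma$.

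A \emph{type} is either the empty word or a word $gv^{-h(g)}$, where $v\in\{u,u'\}$ and $g\neq v$ is any arc. Let $\mathcal R$ be a set containing four elements of each type, called \emph{backups}. For each backup $r$, choose a simple path $\delta_r$ in the unit that joins the two lower corners of the tile and spells the type of $r$. For the empty type, use the bottom side. For the other types, let the paths meet the boundary of the tile only at their ends, and put them in general position. We then have:
\begin{equation}\label{eq:generic}
\parbox{0.85\textwidth}{apart from the corners, a point on three of the four paths of a nonempty type lies on an arc occurring in that type.}
\end{equation}
Choose in the same way a path $\delta$ spelling $u$.

Let $s$ be a large integer. Place $s|\mathcal R|$ units side by side, so that their tiles form a rectangle $\Pi$. Divide the units among the backups so that each backup \emph{owns} $s$ of them. For each $r$, attach a disk along the simple closed curve that follows $\delta$ in the units owned by $r$, follows $\delta_r$ in all other units, and returns along the other three sides of $\Pi$. Call the result $K$.

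Triangulate all units in the same way, with all the chosen curves as subcomplexes. Each backup disk has boundary of length $O(s)$. Triangulate it with a ring of triangles along the boundary and a zigzag inside. Then $K$ has $O(s)$ vertices, and their degrees are bounded independently of $s$.

Let $\mathcal A$ be the disjoint union, over all units, of a copy of $\wh{\partial\Delta^2}$, a cone $p*S$, and an isolated vertex for each arc $f=f_{g,\xi}$, called the \emph{plug} of $f$. To a vertex $a$ of $\Lambda$ assign the graph $Y_a$ in its unit, to the plug of $f$ assign $c_f$, and to $p$ assign the empty set. Put
\[ D_2=\C(\mathcal A,K^\sharp). \]
This complex has dimension two. By Lemma~\ref{lem:collar}(4) it is $5$-large, and every copy of $\wh{\partial\Delta^2}$ in $\mathcal A$ is convex in it.

\subsection{Choosing the labels}

Take disjoint copies $I_r$ of $I$ for $r\in\mathcal R$, one of which is $I$ itself. In a unit owned by $r$, label $\Lambda$ using $I_r$. The units using $I$ then contain $\wh{\partial\Delta^2}$ with its original labels. When discussing a unit owned by $r$ at a setting $\omega$, we write $\xi$ for the restriction of $\omega$ to $I_r$. Label the plug of $f_{g,\xi'}$, using $I_r$, so that it is off exactly when $\xi=\xi'$. Label $K^\sharp$ by Lemma~\ref{lem:log}, using $O(\log s)$ fresh coordinates. Only the switches remain.

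Fix a setting, with puncture $z$. A closed arc, curve, or disk \emph{survives} if it misses $z$, and a backup survives if its disk does. A unit is \emph{damaged} if it contains $z$ and $z$ is not on the boundary of its tile. At most one unit is damaged.

The \emph{basic} arcs of a unit are the edges of $\Gamma_{\xi,z}$ and the surviving arcs that are not edges of $\Gamma$. The \emph{local relations} of a unit are its surviving disks, together with the plugs that are on and whose curves $c_f$ survive. We match each local relation with a basic arc:
\begin{itemize}
\item the disk $u'u^{-1}$ with $u'$;
\item the plug of $f$ with $f$;
\item the disk $w_g$ with $g$ if $g\subset\Gamma_\xi$, and with $f_{g,\xi}$ otherwise.
\end{itemize}
These arcs are basic by Lemma~\ref{lem:robust}(1), and they are distinct because the plug of $f_{g,\xi}$ is off. Put $v=u$ if $u$ survives, and $v=u'$ otherwise. Then $v$ is basic and unmatched. Any other unmatched basic arc is called \emph{loose}. An undamaged unit has no loose arcs.

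We now declare some backups to be \emph{active}. Call a backup \emph{available} if it survives and does not own a damaged unit. Fix an order on $\mathcal R$.
\begin{itemize}
\item If $z$ is in the interior of $\Pi$, the first available backup of empty type is active. One exists, since these backups enter the interior of $\Pi$ only inside their own units.
\item For each loose arc $g$, the first available backup of type $gv^{-h(g)}$ is active. One exists, since at most one of the four owns the damaged unit and, by \eqref{eq:generic}, at most two of the others contain $z$.
\end{itemize}
A backup that survives and is not active is \emph{idle}. Let $E_r$ be the set of settings at which $r$ is idle. It is nonempty, because $r$ is idle when the central vertex of a triangle in another backup disk is off.

The set $E_r$ does not depend on the coordinates in $I_r$. Indeed, $z$ does not depend on them. If $r$ owns the damaged unit then $r$ is not active, and otherwise the loose arcs are determined by $z$ and the coordinates of a different owner.

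Thus $E_r$ depends on $O(\log s)$ coordinates outside $I_r$. Using the binary expansion of its cardinality, partition it into $O(\log s)$ sets whose cardinalities are powers of two. Halve each part using a fresh coordinate, so that Lemma~\ref{lem:label} applies to it. If $s$ is large there are still at most $s$ parts, and further halving with fresh coordinates produces exactly $s$. Label the $s$ switches in the units owned by $r$ so that they are off on these $s$ parts. The neighbors of these switches use only $I_r$, so $D_2$ is now a labeled complex. By construction,
\begin{equation}\label{eq:switch}
\parbox{0.85\textwidth}{exactly one switch owned by $r$ is off if $r$ is idle, and none is off otherwise.}
\end{equation}

\subsection{Verifying that the states are contractible}

\begin{proof}[Proof of Proposition~\ref{prop:cells} for $m=2$]
By Lemmas~\ref{lem:puncture} and~\ref{lem:collar}(3), the state $(D_2)_\omega$ is homotopy equivalent to $\C(\mathcal A_\omega,K^z)$. A plug whose curve does not survive is a cone on a contractible set, and can be discarded. The remains of the disks and arcs that do not survive can be retracted away. In each unit, Lemma~\ref{lem:robust} lets us replace $\C(\Lambda_\xi,\Gamma^z)$ by $\Gamma_{\xi,z}$. So the state is homotopy equivalent to the space $W$ obtained from $\Pi\setminus\{z\}$ by attaching the basic arcs, and then one disk for each local relation, each switch that is on, and each surviving backup. This has the homotopy type of a connected $2$-complex. It therefore suffices to show that $\chi(W)=1$ and $\pi_1(W)=1$.

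The local relations correspond to the matched arcs, and the active backups of nonempty type correspond to the loose arcs. By \eqref{eq:switch}, the switches that are on and the idle backups together correspond to the units, hence to the arcs $v$. Finally, there is an active backup of empty type exactly when $\chi(\Pi\setminus\{z\})$ is $0$ rather than $1$. Thus $\chi(W)=1$.

Consider a unit for which all loops in the open tile minus $z$ are trivial in $W$. Closing up its surviving arcs in the tile, we may regard them as elements of $\pi_1(W)$.

\medskip
\noindent\textbf{Claim.} \emph{If $g=v^{h(g)}$ for every loose arc $g$ of the unit, then the same holds for every surviving arc. If in addition the switch is on, then $v=1$.}
\medskip

Each surviving arc among $u'$ and the $f_{g,\xi'}$ with $\xi'\neq\xi$ is equal to $v$, is loose, or satisfies the equation because of its matched relation. Next, each edge $g$ of $\Gamma_{\xi,z}$ is loose or satisfies the equation because of $w_g$. Every other surviving edge of $\Gamma$ is homotopic in $\C(\Lambda_\xi,\Gamma^z)$ to a path in $\Gamma_{\xi,z}$. This path has the same value of $h$, since $h$ is a cocycle, so the edge satisfies the equation too. Each surviving $f_{g,\xi}$ is now loose or trivial because of $w_g$. Finally, the cycle $S_\xi$ is freely homotopic to a loop in $\Gamma_{\xi,z}$ with $h=\pm1$, so coning it off kills $v$. This proves the Claim.

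The Claim applies at once to the undamaged units. In them every type is a trivial word, and $u=1$ if the switch is on. In particular, $u=1$ in every unit owned by an active backup. If $z$ is in the interior of $\Pi$, the active backup of empty type therefore kills $\partial\Pi$. So in all cases $\pi_1(\Pi\setminus\{z\})$ has trivial image in $\pi_1(W)$.

The active backup chosen for a loose arc $g$ now imposes exactly the relation $g=v^{h(g)}$ in the damaged unit. Hence the Claim applies to that unit as well. It remains to kill $v$ in a unit whose switch is off. Its owner is idle, so $u$ survives and $v=u$. By \eqref{eq:switch} and the Claim, all other factors in the boundary word of the owner are trivial. Thus $v=1$, and $W$ is simply connected.
\end{proof}

\section{Constructing the higher dimensional cells}\label{sec:high}

Throughout this section $m\geq3$, and $D_0,\dots,D_{m-1}$ have been chosen.

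\subsection{Killing free fundamental groups}

The $2$-cell allows us to ignore free fundamental groups in the states.

\begin{lem}\label{lem:free}
Let $T$ be a labeled complex whose states are connected, have free fundamental group, and have no integral homology in degrees at least two. Then $T$ is convex in a labeled complex of dimension at most $\max(\dim T,2)$ whose states are contractible.
\end{lem}

\begin{proof}
Let $I$ support the labels of $T$. Let $Y$ be the barycentric subdivision of the $1$-skeleton $T^{(1)}$, and let $Y_a$ be the star of $a$ in it. If necessary, add edges to $Y$ to make it connected. For $\xi\in\Z_2^I$, Lemma~\ref{lem:collar}(1) gives $Y\simeq\C(T_\xi^{(1)},Y)$. So $\C(T_\xi,Y)$ is connected, and its fundamental group is generated by loops in $Y$. By Lemma~\ref{lem:collar}(2), it is obtained up to homotopy by attaching vertices and edges to $T_\xi$. Its fundamental group is therefore free, and attaching disks along loops in $Y$ that form a free basis makes it contractible.

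Attach such disks to $Y$ for all $\xi$ at once, and triangulate. In each disk belonging to $\xi$, choose disjoint interior triangles, one for each $\xi'\neq\xi$. Remove their interiors to obtain a complex $M$. For each removed triangle add an isolated vertex to $T$, assign to it the boundary of the triangle, and label it to be off exactly at $\xi'$. Call the result $T^+$, and form $\C(T^+,\wh M)$ with the cells on fresh coordinates.

Apply Lemma~\ref{lem:model}(3) at a setting that restricts to $\xi$. The disks belonging to $\xi$ are completely restored. Every other disk has exactly one hole, and retracts to its boundary. So the state is contractible.
\end{proof}

\subsection{Complexes with many sheets}

Januszkiewicz and \'Swi\k{a}tkowski proved the following \cite[Prop.\ 19.1]{JS}. Given a simplex, a finite group for each face of codimension one, and $k\geq6$, there is a $k$-systolic simplex of finite groups having these groups in codimension one and the trivial group in codimension zero. Take all the given groups to be $\Z/q$, and pass to the link of a vertex in the development. This gives the form of their result that we use.

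\begin{thm}[Januszkiewicz--\'Swi\k{a}tkowski]\label{thm:JS}
Let $E$ be a finite set with $|E|\geq2$, and let $q\geq2$. There is a finite $5$-large complex $\Xi$, with vertices colored by $E$, such that every maximal simplex has exactly one vertex of each color and every simplex of codimension one lies in exactly $q$ maximal simplices.
\end{thm}

Let $Z$ be a $5$-large complex of dimension $d$ with at least two $d$-simplices, and write $f_d$ for the number of $d$-simplices of a complex. A \emph{folding} of $Z$ is a $5$-large complex $Q$ with a simplicial map $Q\to Z$ that is injective on simplices, together with a nonempty family of simplicial sections $Z\to Q$, called \emph{sheets}. We require that the images of the sheets be convex, and that any two of them meet in a possibly empty simplex.

\begin{lem}\label{lem:fold}
For each $q\geq2$, there is a folding of $Z$ in which every $d$-simplex lies in exactly $q$ sheets.
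\end{lem}

\begin{proof}
Let $E$ be the set of $d$-simplices of $Z$, and take $\Xi$ from Theorem~\ref{thm:JS}. Call two simplices of $\Xi$ \emph{joinable} if their union spans a simplex. Define a flag complex $Q^+$ as follows. Its vertices are the pairs $(v,\tau)$, where $v$ is a vertex of the cone $o*Z$ and $\tau$ is a possibly empty simplex of $\Xi$ with color set $\{e\in E:v\notin e\}$. Two such pairs are adjacent if their first entries are adjacent and their second entries are joinable.

Suppose that $(v_i,\tau_i)$, for $1\leq i\leq4$, is a square in $Q^+$. If neither $\tau_1,\tau_3$ nor $\tau_2,\tau_4$ were joinable, then choosing a nonadjacent pair of vertices from each would give a square in $\Xi$. So we may assume that $\tau_1$ and $\tau_3$ are joinable. Then $v_1$ and $v_3$ are not adjacent. They are also distinct, since joinable simplices with the same colors are equal. No $e\in E$ contains both, so $\tau_1\cup\tau_3$ is a maximal simplex. By flagness it contains $\tau_2$ and $\tau_4$, which are therefore joinable. It follows in the same way that $v_2$ and $v_4$ are distinct and nonadjacent. This gives a square in $o*Z$, a contradiction. Thus $Q^+$ is $5$-large.

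Let $Q$ be the full subcomplex on the vertices with $v\neq o$. The remaining vertices are the pairs $(o,c)$ with $c$ a maximal simplex. They are pairwise nonadjacent, and the link of each is the image of a section of $Q\to Z$. Since $Q^+$ has no squares, these links are convex in $Q$ and meet pairwise in simplices. Finally, consider a $d$-simplex of $Q$ lying over $e$. The second entries of its vertices span a simplex of $\Xi$ with color set $E\setminus\{e\}$. The $d$-simplex lies in the link of $(o,c)$ exactly when $c$ contains this simplex, which happens for $q$ values of $c$.
\end{proof}

\begin{lem}\label{lem:bundle}
There is an integer $\nu\geq1$, depending only on $Z$, with the following property. For every $b\geq1$, there is a folding $Q$ of $Z$ whose sheets are partitioned into more than $b\,f_d(Q)$ \emph{bundles}. Each bundle consists of $\nu$ positive and $\nu$ negative sheets, and the signed sum of their chain maps $C_d(Z)\to C_d(Q)$ is zero.
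\end{lem}

\begin{proof}
Take a folding $Q'$ from Lemma~\ref{lem:fold}, and let $N$ be its number of sheets. Then $f_d(Q')=Nf_d(Z)/q$. A set of sheets determines a function from the $d$-simplices of $Q'$ to $\{0,\dots,q\}$, by counting. For large $q$ we have $(q+1)^{Nf_d(Z)/q}<2^N$, so two different sets determine the same function. Remove their common members. The remaining two sets have the same size $\nu\geq1$, and we call their members positive and negative. Since orientations pull back from $Z$, the signed sum of their chain maps is zero in degree $d$.

Now apply Lemma~\ref{lem:fold} to $Q'$, with a parameter $q'>b\,f_d(Q')$. This gives a folding $Q$ of $Q'$ with $N'$ sheets, where $f_d(Q)=N'f_d(Q')/q'<N'/b$. Composing each of these sheets with the $2\nu$ chosen sheets of $Q'$ gives a bundle. The composed sheets are convex and meet pairwise in simplices, so they make $Q$ a folding of $Z$.
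\end{proof}

\subsection{Dividing a cube into blocks}

Divide $[0,1]^m$ into $r^m$ equal cubes and take the barycentric subdivision, ordering barycenters by dimension. We call this the \emph{$r$th subdivision}. An $m$-simplex is \emph{positive} or \emph{negative} according to whether its order agrees with the orientation of the cube.

\begin{lem}\label{lem:block}
For every $\nu\geq1$, there is an $r$ such that the $m$-simplices of the $r$th subdivision can be partitioned into \emph{blocks} with the following properties.
\begin{enumerate}
\item Each block consists of $\nu$ positive and $\nu$ negative simplices, which are pairwise disjoint.
\item A facet of $[0,1]^m$ meets at most one member of each block.
\item The union of the members of a block meets at most one member of any other block.
\end{enumerate}
\end{lem}

\begin{proof}
Take $r=2\nu N$. Group the small cubes into $N^m$ boxes, each having $2\nu$ small cubes on a side, and index the boxes by $(\Z/N)^m$. Number the $m$-simplices in each box from $1$ to $t$, compatibly with translation, and write $(y,i)$ for the $i$th simplex in box $y$. The number $t$ is independent of $N$ and divisible by $2\nu$, and half of the simplices in a box are positive. So we can partition $\{1,\dots,t\}$ into sets $\gamma$, each with $\nu$ indices of each sign. Take $N>2^{t+4}$. The blocks are the sets
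\[ \bigl\{\bigl(x+3\cdot2^i(1,\dots,1),\,i\bigr): i\in\gamma\bigr\},\qquad x\in(\Z/N)^m. \]
Two members of a block lie in boxes that differ in every coordinate, which gives (2).

If $(y,i)$ meets $(y',i')$, then each coordinate of $y-y'$ is $0$ or $\pm1$. If moreover $i=i'$, the two simplices are equal. Suppose that members numbered $i\neq j$ of one block meet members numbered $i'$ and $j'$, respectively, of a second block, possibly the same one. Then $3(2^i-2^{i'}-2^j+2^{j'})$ is congruent modulo $N$ to an integer in $[-2,2]$, so it is zero. This forces $i=i'$ and $j=j'$. The two blocks therefore coincide, which gives (3). The case $i'=j'=j$ is impossible, which gives the disjointness in (1).
\end{proof}

\subsection{Assembling the cell}

Put $R=\wh{\partial\Delta^m}$. Let $Z$ be the model of a triangulation of $\partial\Ch(R)$, built on fresh coordinates, and form $\C(R,Z)$ using the models of the mirrors. By Lemmas~\ref{lem:model} and~\ref{lem:collar}, this is a labeled complex of dimension at most $m$, and each state $\C(R,Z)_\omega$ deformation retracts to $Z_\omega$. The complex $R$ has dimension at most $m-1$ and contains $R_\omega\simeq S^{m-1}$, so $H_{m-1}(R)\neq0$. Since $Z_\omega\simeq\partial\Ch(R)\simeq R$, the complex $Z$ has dimension $m-1$ and has at least two simplices of that dimension.

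Now make the following choices, in order.
\begin{itemize}
\item Take $\nu$ from Lemma~\ref{lem:bundle}.
\item Take $r$ from Lemma~\ref{lem:block}, and let $b$ be the resulting number of blocks in a cube.
\item Take a folding $Q$ of $Z$ with more than $b\,f_{m-1}(Q)$ bundles. Label $Q$ by pulling back the labels of $Z$.
\end{itemize}
Let $X=\Ch(Q)$, with each cube given its $r$th subdivision. It has $f_{m-1}(Q)$ cubes of dimension $m$. Divide each of them into blocks, and let $\mathcal B$ be the set of all these blocks. There are more bundles than blocks, so we can assign distinct bundles to the blocks. Match the members $\sigma$ of each block with the sheets $s_\sigma$ of its bundle, preserving signs. Let $s_*$ be a sheet in an unused bundle.

Let $P$ be the model of the skeleton $X^{(m-1)}$, built on the original coordinates. For each $m$-simplex $\sigma$ of $X$, it contains a labeled copy $R_\sigma=\wh{\partial\sigma}$ of $R$. Let $J=(\Z/3)^{\mathcal B}$, with standard basis $(t_\beta)_{\beta\in\mathcal B}$. Take copies $P_j$ and $Q_j$ of $P$ and $Q$ for each $j\in J$, and one more copy $R_*$ of $R$. We call these the \emph{pieces}. Form a complex $T$ by joining them with the following collars:
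\begin{enumerate}
\item[(a)] for each $j$, the collar $\C(Q_j,P_j)$ defined by the models of the mirrors of $X$;
\item[(b)] for each $j$, each $\beta\in\mathcal B$, and each $\sigma\in\beta$, a copy of $\C(R,Z)$ joining $R_\sigma\subset P_j$ to $s_\sigma(Z)\subset Q_{j+t_\beta}$;
\item[(c)] a copy of $\C(R,Z)$ joining $R_*$ to $s_*(Z)\subset Q_0$.
\end{enumerate}

\begin{lem}\label{lem:large}
The complex $T$ is a labeled complex of dimension at most $m$, and $R_*$ is convex in it.
\end{lem}

\begin{proof}
The dimension bound and the convexity of $R_*$ follow from the corresponding facts for the collars. Every edge between two pieces joins labels with disjoint supports. It remains to show that $T$ is $5$-large.

Consider the graph whose vertices are the pieces, with an edge between two pieces when a collar joins them. It is connected and bipartite. It has no $4$-cycles, since a sum of two elements of $\{0\}\cup\{t_\beta\}$ determines its summands. Thus a clique in $T$ meets at most two pieces, and a square meets at most three.

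The subcomplex spanned by two adjacent pieces is $5$-large. In case (a) this is Lemma~\ref{lem:model}(3). In cases (b) and (c), attach the copies of $\C(R,Z)$ to $Q$ one at a time. A sheet remains convex after collars have been attached to other sheets, because sheets meet in simplices. So Lemma~\ref{lem:glue} applies at each step. In case (b) we then glue on $P$ along the union of the $R_\sigma$ with $\sigma\in\beta$. This union is disjoint by Lemma~\ref{lem:block}(1), and convex in $P$ by Lemma~\ref{lem:model}(1), so Lemma~\ref{lem:glue} applies once more.

Suppose that a square meets three pieces. These form a path, and the square has opposite vertices $x,x'$ in the two end pieces. It suffices to show that the common neighbors of $x$ and $x'$ in the middle piece span a simplex.

First let the middle piece be $Q_j$. If $x$ or $x'$ lies in $P_j$, its neighbors in $Q_j$ already span a simplex. Otherwise the neighbors of $x$ lie in one sheet and those of $x'$ lie in another, and these sheets meet in a simplex.

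Now let the middle piece be $P_j$. We may assume that $x\in Q_{j+t_\beta}$ for some block $\beta$. The neighbors of $x'$ in $P_j$ have their carriers in a single mirror, or in the union of the members of a single block $\beta'\neq\beta$. The $m$-cube containing $\beta$ meets any mirror, and any other $m$-cube, within one of its facets. So by Lemma~\ref{lem:block}(2) and (3), the common neighbors all lie in one $R_\sigma$ with $\sigma\in\beta$. The neighbors of $x$ in $R_\sigma$ span a simplex, as required.
\end{proof}

\begin{lem}\label{lem:homology}
Every state of $T$ is connected, has free fundamental group, and has no integral homology in degrees at least two.
\end{lem}

\begin{proof}
Fix $\omega$, and put $U_j=\C(Q_j,P_j)_\omega$. By Lemmas~\ref{lem:model} and~\ref{lem:collar}(1), we have $U_j\simeq(P_j)_\omega\simeq X^{(m-1)}$. Since $X$ is contractible of dimension $m$, this is a wedge of $(m-1)$-spheres up to homotopy. The boundary map identifies the simplicial chain group $C_m(X)$ with $H_{m-1}(U_j)$.

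Choose a deformation retraction of $\C(R,Z)_\omega$ to $Z_\omega$, and let $g\colon R_\omega\to Z_\omega$ be the resulting map. We may discard the collar (c), and replace each collar (b) by the mapping cylinder of $g$. The same $g$ serves for all of them, since they all carry the same labels. So $T_\omega$ is homotopy equivalent to a connected graph of spaces, with vertex spaces $U_j$ and with one edge space $R_\omega\simeq S^{m-1}$ for each pair $(j,\sigma)$. These spaces are simply connected because $m\geq3$, so $\pi_1(T_\omega)$ is free. By the Mayer--Vietoris sequence, the only possible homology in degrees at least two is given by
\[ 0\longrightarrow H_m(T_\omega)\longrightarrow\bigoplus_{j\in J}C_m(X)\xrightarrow{\ 1-\psi\ }\bigoplus_{j\in J}C_m(X)\longrightarrow H_{m-1}(T_\omega)\longrightarrow0. \]
Here $\psi$ sends the simplex $\sigma\in\beta$ in the $j$th summand to the class
\[ (s_\sigma)_*g_*[R_\omega]\in H_{m-1}(U_{j+t_\beta})=C_m(X). \]

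We claim that $\psi^2=0$. By Lemma~\ref{lem:bundle}, $\psi$ vanishes on the signed sum of the members of a block. It therefore vanishes on the fundamental chain of each $m$-cube of $\Ch(Q)$. On the other hand, the image of $\psi$ is generated by classes of cycles in the $(Q_j)_\omega$. By Lemma~\ref{lem:collar}(1), such a cycle is homologous in $U_j$ to a cycle in the model of $\partial\Ch(Q)$. Now $\partial\Ch(Q)$ is a subcomplex of the unsubdivided cube complex $\Ch(Q)$, which is contractible. So the unique $m$-chain bounded by an $(m-1)$-cycle in $\partial\Ch(Q)$ is an integral combination of whole cubes. This proves the claim.

Thus $1-\psi$ has inverse $1+\psi$, and both homology groups vanish.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:cells} for $m\geq3$]
By Lemmas~\ref{lem:large}, \ref{lem:homology}, and~\ref{lem:free}, the complex $T$ is convex in a labeled complex $D_m$ of dimension at most $m$ whose states are contractible. The subcomplex $R_*=\wh{\partial\Delta^m}$ is convex in $T$, hence in $D_m$, and it carries its original labels. So $D_m$ is an $m$-cell. This completes the induction, and with it the proofs of Theorem~\ref{thm:general} and the Main Theorem.
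\end{proof}

\end{document}
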